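\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Theorem}{Theorem}
\newtheorem{Note}{Note}
\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\SS{\mathbb{S}^{d-1}}
\def\OO{\mathcal{O}}
\def\FF{\mathcal{F}}
\def\Im{\mathrm{Im}}
\title[Inverse backscattering for obstacles]{Inverse backscattering for
obstacles, zero energy states and Gamow vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study the inverse backscattering problem for obstacles in $\RR^d$. A
plane wave is sent from each direction, and only the echo returning toward
the source is recorded. Uniqueness was known under geometric restrictions
such as convexity.

We show that these data determine an {\em arbitrary} compact sound-soft
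obstacle with connected exterior, in every dimension $d\ge2$. The obstacle
need not be convex, connected or smooth. Any infinite bounded set of
frequencies and any open set of directions suffice. The proof is
constructive: the part of the amplitude that ramifies at zero energy yields
all the multipole moments of the equilibrium charge.

In even dimensions we also prove uniqueness for arbitrary smooth sound-hard
obstacles. There the logarithm of the frequency can be treated as an
independent variable. The first pole in this variable has rank one, and its
residue gives a Gamow vector which determines the obstacle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In radar and sonar the emitter and the receiver are often the same device.
One then measures the scattering amplitude only in the direction opposite
to the incident wave. The inverse backscattering problem asks whether this
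function of direction and frequency determines the scatterer. The question
is an old one; see \cite{CK} for obstacles and \cite{ER,RU} for potentials.

The classical uniqueness proofs for obstacles, starting with Schiffer's
\cite{CK}, first recover a wave outside the obstacle from its far field in
all directions. Backscattering supplies a single value of each far field,
so there is no wave to start from.

Most of what is known comes instead from high frequencies. Majda showed
that the data determine a strictly convex obstacle, and the convex hull of
a general smooth one \cite{M1,M2}. For strictly convex obstacles Li, Liu
and Shi recover the boundary condition as well \cite{LLS}. Convex polyhedra
are treated in \cite{LL}, and some analytic obstacles, with few directions,
in \cite{Ch}. At a fixed frequency there is a linearized result at the
circle \cite{KR}, and a convex set associated with the scatterer can be
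computed \cite{HKS}. High frequency echoes travel along rays, and the rays
may never reach some parts of a nonconvex boundary. We know of no earlier
uniqueness theorem for general nonconvex obstacles, in any dimension.

\subsection{Backscattering and the branch point at zero energy}

Our method comes from the work of Costin and Huang on Gamow vectors
\cite{CH}. They continue the Green's function of a one dimensional
Schr\"odinger operator around the branch point at zero energy. The
evolution splits into a dispersive part, produced by the branch point, and
a sum of Gamow vectors, produced by the poles. The splitting is unique, so
each part can be read off the wave function. For potentials with power-like
tails they also write the Jost functions as analytic functions of two
variables, $\epsilon$ and $\epsilon\log\epsilon$.

Separating a branch point or a pole from the rest is an operation in the
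frequency variable. It can therefore be carried out on the backscattering
data. Suppose that the separated part of the scattering amplitude has rank
one. By reciprocity it has the form $\gamma(\theta)\gamma(-\omega)$, where
$\omega$ is the incident direction and $\theta$ the outgoing one. In the
backward direction $\theta=-\omega$ this is a {\em square}. Taking the
square root gives one complete far field, and this is enough to find an
obstacle.

It remains to produce such a part for every obstacle. In the sound-soft
case we use the leading term of the jump at the branch point. In the
sound-hard case, in even dimensions, we use a pole in the logarithmic
variable.

Several ingredients are classical. The jump formula is the unitarity
relation, and low frequency expansions are the subject of \cite{DK}.
Harmonic moments have been extracted from such expansions in photoacoustic
tomography, see e.g. \cite{KU}. Positivity at imaginary frequencies goes
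back to Lax and Phillips \cite{LP}, and relations between the sheets in
even dimensions are studied in \cite{ChH}. Labreuche showed that one
resonance together with its resonant state determines a sound-soft obstacle
\cite{La}. What is new here is that such a state can always be obtained
from backscattering.

\section{Setting and main results}

Let $\OO\subset\RR^d$, $d\ge2$, be compact, with connected complement
$\Omega$. Let $G_k$ be the outgoing fundamental solution of $-\Delta-k^2$.
For $k>0$ and $\omega\in\SS$, the total field solves $(\Delta+k^2)u=0$ in
$\Omega$, and
\begin{equation}\label{far}
u(x)=e^{ik\omega\cdot x}-G_k(x)\big(A(k,x/|x|,\omega)+O(|x|^{-1})\big),
\qquad |x|\to\infty .
\end{equation}
We consider two kinds of obstacles.

(a) {\em Soft.} $\OO$ is not polar (that is, it has positive capacity), and
$\chi u\in H^1_0(\Omega)$ for all $\chi\in C_c^\infty(\RR^d)$. This
includes screens, cracks and fractal sets.

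(b) {\em Hard.} $\OO$ is the closure of a nonempty open set with smooth
boundary, and $\partial_\nu u=0$ on $\partial\OO$. The normal $\nu$ points
into $\Omega$.

In both cases $\OO$ may be disconnected. The backscattering amplitude is
\[
\beta(k,\omega)=A(k,-\omega,\omega).
\]

We write $d\omega$ for the rotation invariant measure of mass one on $\SS$,
and set $\sigma=\pi(2\pi)^{-d}|\SS|$. For $d\ge3$ let $F=G_0$ and $\tau=0$.
For $d=2$ let
\[
F(x)=\frac1{2\pi}\log\frac R{|x|},\qquad
\tau(k)=\frac i4-\frac1{2\pi}\log\frac{kRe^{\gamma_E}}2 ,
\]
where $\gamma_E$ is Euler's constant and $R$ is fixed and large compared to
all the obstacles under consideration.

The {\em equilibrium charge} of a soft obstacle is the measure $\rho$ on
$\OO$ whose potential $F*\rho$ equals one on $\OO$, outside a polar set.
Let $c>0$ be its mass and let $\eta(k)=(1+c\,\tau(k))^{-1}$.

\begin{Proposition}\label{P1}
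Let $\OO$ be soft.

(i) We have $1/\beta(k,\omega)-\tau(k)\to1/c$ as $k\to0$.

(ii) Let $Y$ be a homogeneous harmonic polynomial of degree $n$, and let
$d_n=d(d+2)\cdots(d+2n-2)$, $d_0=1$. Then
\begin{multline}\label{inv}
\iint Y(x+y)\,d\rho(x)\,d\rho(y)\\
=\lim_{k\to0}\frac{i\,d_n}{\sigma\,(ik)^n\,k^{d-2}\,|\eta(k)|^2}
\int_{\SS}\big(\beta(k,\omega)-\overline{\beta(k,-\omega)}\big)
Y(\omega)\,d\omega .
\end{multline}
\end{Proposition}

Below, $\Sigma$ is an arbitrary nonempty open subset of $\SS$.

\begin{Theorem}\label{T1}
Let $\OO_1,\OO_2$ be soft obstacles in $\RR^d$, $d\ge2$, and let
$I\subset(0,\infty)$ be an infinite bounded set. If $\beta_1=\beta_2$ on
$I\times\Sigma$, then $\OO_1$ and $\OO_2$ differ by a polar set.

In particular $\OO_1=\OO_2$ if both are closures of open sets or, more
generally, if neither has a nonempty relatively open polar subset.
\end{Theorem}

\begin{Theorem}\label{T2}
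Let $\OO_1,\OO_2$ be hard obstacles in $\RR^d$, $d$ even, and let
$I\subset(0,\infty)$ be a nonempty open interval. If $\beta_1=\beta_2$ on
$I\times\Sigma$, then $\OO_1=\OO_2$.
\end{Theorem}

\begin{Note}{\rm
(i) Polar sets do not scatter, so the conclusion of Theorem \ref{T1} cannot
be improved.

(ii) The frequencies in $I$ need not be small or large, and no bound on the
size of the obstacles is assumed.}
\end{Note}

\begin{Corollary}\label{C}
In even dimensions, and in particular in the plane, $\beta$ on an interval
of frequencies determines whether a smooth obstacle is soft or hard, and
determines the obstacle.
\end{Corollary}

\section{Proofs of Main Results}

\subsection{Integral reformulation of the problem}\label{S1}

We begin with soft obstacles, using the formulation for arbitrary compact
sets found e.g. in \cite{Cae}. Let $X$ be the space of distributions in
$H^{-1}(\RR^d)$ supported in $\OO$. Its dual is
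$X'=H^1(\RR^d)/H^1_0(\Omega)$, and every function in $H^1_{loc}$ defines an
element of $X'$. The pairing $\langle\cdot,\cdot\rangle$ is bilinear, and
$f\otimes g$ is the operator $h\mapsto\langle g,h\rangle f$. Define
\[
S_k,S_0:X\to X',\qquad S_k\phi=G_k*\phi,\qquad S_0\phi=F*\phi .
\]
Both operators are symmetric. We write $\bar S_k$ for the operator with
kernel $\overline{G_k}$.

The operator $S_0$ is coercive. Indeed, if $d\ge3$, or if
$\langle\phi,1\rangle=0$, then $\langle S_0\phi,\bar\phi\rangle$ is a
positive multiple of $\int|\xi|^{-2}|\hat\phi|^2d\xi$. For $d=2$ the
remaining direction is controlled by the term
$(2\pi)^{-1}\log R\,|\langle\phi,1\rangle|^2$, since $R$ is large. The
equilibrium charge is $\rho=S_0^{-1}1$, and $c=\langle\rho,1\rangle$.

For $k>0$ the difference $S_k-S_0$ is compact. If $S_k\phi=0$, then
$w=G_k*\phi$ is an outgoing solution of the homogeneous Dirichlet problem.
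By Rellich's lemma and the connectedness of $\Omega$, $w=0$ in $\Omega$.
Since $w$ is locally in $H^1_0(\Omega)$, it vanishes a.e. on $\OO$ as well,
so $\phi=0$. Thus $S_k$ is invertible.

With $e_\zeta(x)=e^{\zeta\cdot x}$, the total field is
$u=e_{ik\omega}-G_k*S_k^{-1}e_{ik\omega}$. Comparing with (\ref{far}) we
get $A(k,\theta,\omega)=\langle S_k^{-1}e_{ik\omega},e_{-ik\theta}\rangle$.
Hence
\begin{equation}\label{beta}
\beta(k,\omega)=\langle S_k^{-1}e_{ik\omega},e_{ik\omega}\rangle,\qquad
\overline{\beta(k,-\omega)}
=\langle\bar S_k^{-1}e_{ik\omega},e_{ik\omega}\rangle .
\end{equation}
In particular $\beta$ is real analytic on $(0,\infty)\times\SS$.

\subsection{The jump at the branch point}

The kernel $\overline{G_k}$ is the continuation of $G_k$ along half a turn
around $k=0$. The jump is
\begin{equation}\label{jump}
G_k(x)-\overline{G_k(x)}=i\sigma k^{d-2}\int_{\SS}e^{ik\omega\cdot x}\,
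d\omega .
\end{equation}

\begin{Lemma}\label{L1}
As $k\to0$, the operators $S_k^{-1}$ are uniformly bounded, and
\begin{equation}\label{M}
M_k:=\frac{i\,(S_k^{-1}-\bar S_k^{-1})}{\sigma k^{d-2}|\eta(k)|^2}
\longrightarrow\rho\otimes\rho
\end{equation}
in the norm of operators from $X'$ to $X$.
\end{Lemma}

\begin{proof}
The expansion of the Hankel function at zero gives
\[
S_k=S_0+\tau\,1\otimes1+\mathcal E_k ,
\]
where $\|\mathcal E_k\|=o(1)$ for $d\ge3$, and
$\|\mathcal E_k\|=O(k^2\log k)$ for $d=2$. One checks directly that
\[
(S_0+\tau\,1\otimes1)^{-1}=S_0^{-1}-\tau\eta\,\rho\otimes\rho .
\]
This operator is uniformly bounded for small $k$, and it maps $1$ to
$\eta\rho$. Recall that $\eta=1$ for $d\ge3$, while $|\eta|$ is of order
$1/|\log k|$ for $d=2$. Therefore $S_k^{-1}$ is uniformly bounded, and
\begin{equation}\label{one}
S_k^{-1}1=\eta\rho+O(\|\mathcal E_k\|)=\eta\,(\rho+o(1)).
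\end{equation}

By (\ref{jump}), $S_k-\bar S_k=i\sigma k^{d-2}(1\otimes1+O(k^2))$. Insert
this in $S_k^{-1}-\bar S_k^{-1}=-\bar S_k^{-1}(S_k-\bar S_k)S_k^{-1}$ and
use the symmetry of $S_k^{-1}$. We obtain
\[
M_k=|\eta|^{-2}\Big((\bar S_k^{-1}1)\otimes(S_k^{-1}1)+O(k^2)\Big).
\]
Since $\rho$ is real, (\ref{M}) follows from (\ref{one}).
\end{proof}

\subsection{Proof of Proposition \ref{P1}}

(i) In $X'$ we have $e_{ik\omega}=1+O(k)$. By (\ref{beta}) and (\ref{one}),
\[
\beta=c\eta+O(k+\|\mathcal E_k\|).
\]
Since $1/(c\eta)=1/c+\tau$, the claim follows. (For $d=2$ the error in
$1/\beta$ is $O(k\log^2k)$.)

(ii) By (\ref{beta}) and (\ref{M}), the expression under the limit in
(\ref{inv}) equals
\begin{equation}\label{expr}
\frac{d_n}{(ik)^n}\int_{\SS}\langle M_ke_{ik\omega},e_{ik\omega}\rangle
\,Y(\omega)\,d\omega .
\end{equation}
Regard the bilinear form of $M_k$ as a linear functional on polynomials in
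$(x,y)$, denoted $M_k[\,\cdot\,]$. Expand both exponentials by Taylor's
formula in $X'$. Since $M_k$ is uniformly bounded,
\[
\langle M_ke_{ik\omega},e_{ik\omega}\rangle
=\sum_{p=0}^n\frac{(ik)^p}{p!}\,M_k\big[(\omega\cdot(x+y))^p\big]
+O(k^{n+1}),
\]
uniformly in $\omega$. By the Funk--Hecke formula,
$\int(\omega\cdot\xi)^pY(\omega)\,d\omega$ vanishes for $p<n$ and equals
$n!\,Y(\xi)/d_n$ for $p=n$. Thus (\ref{expr}) is $M_k[Y(x+y)]+O(k)$, and
Lemma \ref{L1} gives (\ref{inv}). \qed

\subsection{Extracting the square root; proof of Theorem \ref{T1}}
\label{S4}

By analyticity in $\omega$ we may take $\Sigma=\SS$. If $I$ accumulates at
a positive number, then $\beta_1=\beta_2$ for all $k>0$. Otherwise $I$
accumulates at zero. In both cases $\beta_1=\beta_2$ along a sequence
$k\to0$. By Proposition \ref{P1}, the two obstacles have the same $c$,
hence the same $\eta$, and hence the same left side in (\ref{inv}) for
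every $Y$.

Let $\mathcal H_n$ be the space of homogeneous harmonic polynomials of
degree $n$. For $Y\in\mathcal H_n$, the polynomial $Y(x+y)$ is harmonic in
$x$ and in $y$ separately. So for $n\ge1$
\[
Y(x+y)=Y(x)+Y(y)+\sum_{p=1}^{n-1}Y_p(x,y),\qquad
Y_p\in\mathcal H_p\otimes\mathcal H_{n-p},
\]
and therefore
\begin{equation}\label{rec}
2c\int Y\,d\rho=\iint Y(x+y)\,d\rho\,d\rho
-\sum_{p=1}^{n-1}\iint Y_p\,d\rho\,d\rho .
\end{equation}
The last sum involves only harmonic moments of $\rho$ of degree less than
$n$. Since $c>0$, induction on $n$ shows that $\rho_1$ and $\rho_2$ have
the same harmonic moments. By the multipole expansion, the functions
$v_j=1-F*\rho_j$ agree near infinity.

We now use three facts of classical potential theory \cite{AG,HKM}. First,
$v_j$ is positive and harmonic in $\Omega_j$. (For $d=2$ it is a multiple
of the Green's function with pole at infinity.) Second, $v_j$ tends to zero
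at every point of $\partial\Omega_j$ outside a polar set; this is Kellogg's
theorem. Third, removing a relatively closed polar set from a domain leaves
it connected.

Let $\Omega_\infty$ be the unbounded component of $\Omega_1\cap\Omega_2$.
Then $v_1=v_2$ in $\Omega_\infty$. Consider
\[
Z=\Omega_1\cap\partial\Omega_\infty\subset\partial\Omega_2 .
\]
If $x\in Z$ is approached from $\Omega_\infty$, then $v_2\to v_1(x)>0$.
Hence $Z$ is polar, and $\Omega_1\setminus Z$ is connected. The set
$\Omega_\infty$ is open and relatively closed in $\Omega_1\setminus Z$, so
the two coincide. It follows that $\OO_2\setminus\OO_1\subset Z$ is polar.
The same holds with the indices exchanged.

The last assertion of the theorem follows because $\OO_2\setminus\OO_1$ is
relatively open in $\OO_2$, and vice versa. \qed

\subsection{Hard obstacles: analyticity on the Riemann surface of the log}

A hard obstacle carries no charge at zero energy, and the leading jump has
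rank $d$ or more. We look for a pole instead. Let $d$ be even, put
$\kappa=-ik$, and write the fundamental solution as
\[
\mathcal G_\kappa(x)=(2\pi)^{-d/2}(\kappa/|x|)^{d/2-1}K_{d/2-1}(\kappa|x|).
\]
For integer $\ell$, the function $K_\ell(s)-(-1)^{\ell+1}I_\ell(s)\log s$
is single valued. Hence, for $m\in\ZZ$,
\begin{equation}\label{turn}
\mathcal G_{e^{2\pi im}\kappa}(x)=\mathcal G_\kappa(x)
+z_m\int_{\SS}e^{\kappa\omega\cdot x}\,d\omega,\qquad
z_m=2im(-1)^{d/2}\sigma\kappa^{d-2}.
\end{equation}

Define the double layer potential and its normal derivative by
\[
D\varphi(x)=\int_{\partial\OO}\partial_{\nu(y)}\mathcal G_\kappa(x-y)
\varphi(y)\,dS(y),\qquad N_\kappa\varphi=-\partial_\nu D\varphi .
\]
We recall the standard properties \cite{McL}. The family
$N_\kappa:H^{1/2}(\partial\OO)\to H^{-1/2}(\partial\OO)$ is holomorphic on
the Riemann surface of $\log\kappa$, and $N_\kappa-N_1$ is compact. If
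$w=D\varphi$ has exterior and interior traces $w_+$ and $w_-$, then
$\varphi=w_+-w_-$. For $\kappa>0$,
\begin{equation}\label{energy}
\langle N_\kappa\varphi,\bar\varphi\rangle
=\int_{\RR^d\setminus\partial\OO}\big(|\nabla w|^2+\kappa^2|w|^2\big)\,dx ,
\end{equation}
so $N_\kappa$ is coercive. By the analytic Fredholm theorem,
$N_\kappa^{-1}$ is meromorphic on the whole Riemann surface.

Let $\psi_\omega=\partial_\nu e^{\kappa\omega\cdot x}$. The total field for
the incident wave $e^{\kappa\omega\cdot x}$ is
$e^{\kappa\omega\cdot x}+DN_\kappa^{-1}\psi_\omega$. Thus, for $k>0$
outside a discrete set,
\begin{equation}\label{b}
\beta(k,-\omega)=-b(-ik,\omega),\qquad
b(\kappa,\omega):=\langle N_\kappa^{-1}\psi_\omega,\psi_\omega\rangle .
\end{equation}
Under the hypothesis of Theorem \ref{T2} we therefore have $b_1=b_2$ on the
whole Riemann surface, for all $\omega\in\SS$.

{\em From now on $\kappa>0$ is fixed}, and $N=N_\kappa$. We give
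$H^{1/2}(\partial\OO)$ the inner product
$(\varphi,\varphi')=\langle N\varphi,\bar\varphi'\rangle$, with norm
$\|\cdot\|_N$. For $g\in L^2(\SS)$ set
\[
V_g(x)=\int_{\SS}e^{\kappa\omega\cdot x}g(\omega)\,d\omega,\qquad
\check g(\omega)=g(-\omega).
\]
Define the far field map $\FF$ and the operator $H$ by
\[
\FF\varphi(\omega)=\langle\psi_\omega,\varphi\rangle,\qquad
H\varphi=N^{-1}\partial_\nu V_{(\FF\varphi)\check{}}\;.
\]
Then
\begin{equation}\label{H}
(H\varphi,\varphi')=\int_{\SS}\FF\varphi(-\omega)\,
\overline{\FF\varphi'(\omega)}\,d\omega .
\end{equation}
So $H$ is compact and self-adjoint, and it preserves real functions.

By (\ref{turn}), $N_{e^{2\pi im}\kappa}=N(1-z_mH)$. This is invertible,
since $z_m$ is imaginary. With $\varphi_\omega=N^{-1}\psi_\omega$ we get
\begin{equation}\label{f}
b(e^{2\pi im}\kappa,\omega)=f(z_m,\omega),\qquad
f(z,\omega):=\big((1-zH)^{-1}\varphi_\omega,\varphi_\omega\big).
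\end{equation}
The function $f$ is meromorphic in $z\in\CC$. It is the backscattering
amplitude with $\log\kappa$ made into an independent variable.

\begin{Lemma}\label{L2}
Under the hypothesis of Theorem \ref{T2}, $f_1=f_2$.
\end{Lemma}

\begin{proof}
For real $\mu$ we have $|1-z\mu|\ge|\Im\,z|/|z|$. By the spectral theorem,
$(f_1-f_2)/z$ is bounded and holomorphic in the half plane $\Im\,z>1$. By
(\ref{f}) it vanishes at the points $z_m$ of this half plane. These form an
arithmetic progression on the imaginary axis, and so violate the Blaschke
condition. Hence $f_1=f_2$ there, and then everywhere.
\end{proof}

\subsection{The first pole for small $\kappa$}

\begin{Lemma}\label{L3}
If $\kappa>0$ is small enough, the largest eigenvalue of $H$ is positive
and simple.
\end{Lemma}

\begin{proof}
We show that the largest eigenvalue is at least
$\kappa^2|\OO|(1+O(\kappa))$, while the second one is at most $C\kappa^3$.
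It suffices to consider real $\varphi$.

Take first $\varphi=1$. By the divergence theorem,
\[
\FF1(\omega)=\kappa^2\int_\OO e^{\kappa\omega\cdot x}dx
=\kappa^2|\OO|(1+O(\kappa)).
\]
Inside $\OO$ we have $w=D1=-1+\kappa^2\mathcal G_\kappa*\mathbf 1_\OO\ge-1$
and $\Delta w=\kappa^2w$. Therefore
\[
\|1\|_N^2=-\int_{\partial\OO}\partial_\nu w\,dS=-\kappa^2\int_\OO w\,dx
\le\kappa^2|\OO| .
\]
Together with (\ref{H}) this gives the first bound.

Now let $\varphi$ belong to the hyperplane $\int\FF\varphi\,d\omega=0$, and
let $g$ be the even part of $\FF\varphi$. By (\ref{H}),
$(H\varphi,\varphi)\le\|g\|^2$. Since $\int g\,d\omega=0$ and
$\int\omega g\,d\omega=0$, we have
$\|V_g\|_{C^1(\OO)}\le C\kappa^2\|g\|$. With $w=D\varphi$, Green's formula
in $\OO$ gives
\begin{equation}\label{gg}
\|g\|^2=\langle\partial_\nu V_g,\varphi\rangle
=\int_{\partial\OO}w_+\,\partial_\nu V_g\,dS
-\int_\OO\big(\nabla V_g\cdot\nabla w+\kappa^2V_gw\big)\,dx .
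\end{equation}
By (\ref{energy}), the last integral is $O(\kappa^2\|g\|\,\|\varphi\|_N)$.

To bound $w_+$, fix a ball $B_r$ containing $\OO$ in its interior. On each
ray,
\[
w(r\theta)^2\le2\int_r^\infty|w\,\partial_sw|\,ds
\le\kappa^{-1}\int_r^\infty\big(|\partial_sw|^2+\kappa^2w^2\big)\,ds .
\]
Hence $\|w\|^2_{L^2(\partial B_r)}\le C\kappa^{-1}\|\varphi\|_N^2$. By the
Poincar\'e and trace inequalities in the connected set $\Omega\cap B_r$,
the same bound holds for $\|w_+\|^2_{L^2(\partial\OO)}$. So (\ref{gg})
yields $\|g\|\le C\kappa^{3/2}\|\varphi\|_N$.

Thus $(H\varphi,\varphi)\le C\kappa^3\|\varphi\|_N^2$ on a hyperplane, and
the min-max principle completes the proof.
\end{proof}

\subsection{Connection with Gamow vectors; proof of Theorem \ref{T2}}

Choose $\kappa$ so that Lemma \ref{L3} applies to both obstacles.

Consider one of them. Let $\mu\ne0$ be an eigenvalue of $H$, with
orthogonal projection $\Pi_\mu$. The residue of $f(\cdot,\omega)$ at
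$z=1/\mu$ is $-\mu^{-1}\|\Pi_\mu\varphi_\omega\|_N^2$. If $\varphi$ is a
corresponding eigenvector, then $(\varphi,\varphi_\omega)=\FF\varphi(\omega)$.
This is not identically zero in $\omega$, because $H\varphi\ne0$. So every
nonzero eigenvalue of $H$ produces a pole of $f(\cdot,\omega)$ for some
$\omega$, and there are no other poles.

By Lemma \ref{L2}, $H_1$ and $H_2$ thus have the same largest eigenvalue
$\mu>0$. Let $\varphi_j$ be real unit eigenvectors for $\mu$, and let
$\gamma_j=\FF_j\varphi_j$. Since $\mu$ is simple for both operators,
equality of the residues reads
\[
\gamma_1(\omega)^2=\gamma_2(\omega)^2,\qquad\omega\in\SS .
\]
Both functions are real analytic. After changing the sign of $\varphi_2$ if
necessary, $\gamma_1=\gamma_2=:\gamma$. Set
\[
\Gamma_j=D_j\varphi_j+\mu^{-1}V_{\check\gamma}\quad\text{in }\Omega_j .
\]
This function is smooth up to the boundary and solves
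$\Delta\Gamma_j=\kappa^2\Gamma_j$. The equation
$H_j\varphi_j=\mu\varphi_j$ says that $\partial_\nu\Gamma_j=0$ on
$\partial\OO_j$.

\begin{Note}{\rm
$\Gamma_j$ is the double layer potential formed with the kernel
(\ref{turn}), with $z_m$ replaced by $1/\mu$. It satisfies the boundary
condition with no incident wave. In this sense it is the Gamow vector of
the pole $z=1/\mu$.}
\end{Note}

The function $\Gamma_j$ is not identically zero. Otherwise the entire
solution $V_{\check\gamma}$ would decay at infinity, and would vanish by
the maximum principle. This would give $H_j\varphi_j=0$.

By the addition theorem for $\mathcal G_\kappa$, the values of $D\varphi$
for large $|x|$ are determined by the spherical harmonic coefficients of
$\FF\varphi$. Hence $\Gamma_1=\Gamma_2$ near infinity, and then in the
unbounded component $\Omega_\infty$ of $\Omega_1\cap\Omega_2$.

We finish with a version of Schiffer's argument. Consider the bounded open
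set $W=\Omega_1\setminus\overline{\Omega_\infty}$. Each point of
$\partial W$ is of one of two types.

\begin{itemize}
\item It lies on $\partial\OO_1$. There $\nabla\Gamma_1$ is tangent to
$\partial\OO_1$.
\item It lies in $\Omega_1\cap\partial\Omega_\infty\subset\partial\OO_2$.
There $\nabla\Gamma_1=\nabla\Gamma_2$ by continuity, so $\nabla\Gamma_1$ is
tangent to $\partial\OO_2$.
\end{itemize}

The set $W$ may be irregular, but $\partial W$ has finite
$(d-1)$-dimensional measure. So $W$ has finite perimeter, and the
Gauss--Green formula holds on it. Moreover, almost everywhere on the part
of its reduced boundary contained in $\partial\OO_j$, the measure theoretic
normal is normal to $\partial\OO_j$. For these facts see
\cite[Chapters 2 and 3]{AFP}. Apply the Gauss--Green formula to a smooth
extension of the vector field $\Gamma_1\nabla\Gamma_1$. The boundary term
vanishes, and
\[
\int_W\big(|\nabla\Gamma_1|^2+\kappa^2\Gamma_1^2\big)\,dx=0 .
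\]
Since $\Gamma_1$ is real analytic and not identically zero in the connected
set $\Omega_1$, the set $W$ is empty. Thus
$\Omega_1\subset\overline{\Omega_2}$, which means that
$\OO_2\subset\OO_1$. The opposite inclusion follows by symmetry. \qed

\subsection{Proof of Corollary \ref{C}}

Continue $\beta$ meromorphically from $\kappa=-ik$ to $\kappa>0$. For a
soft obstacle the result is positive, by (\ref{beta}) and the coercivity of
convolution with $\mathcal G_\kappa$ on $X$. For a hard obstacle it is
negative or zero, by (\ref{b}) and (\ref{energy}). So the type is
determined, and Theorem \ref{T1} or Theorem \ref{T2} applies. \qed

\section{Examples: the ball, a star and the hard disk}

{\em The ball.} For a soft ball in $\RR^3$ with center $x_0$ and radius
$a$, separation of variables gives
\[
\beta(k,\omega)-\overline{\beta(k,-\omega)}
=-8\pi ika^2\,e^{2ik\omega\cdot x_0}\,(1+O(k)).
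\]
Here $\sigma=1/(2\pi)$. With $Y=1$, formula (\ref{inv}) gives
$c^2=16\pi^2a^2$, in agreement with $c=4\pi a$. With $Y$ of degree one it
gives $2c^2Y(x_0)$, which locates the center.

{\em A star.} Identify $\RR^2$ with $\CC$, and let
$\OO=\{\xi:\xi^3\in[0,1]\}$ be soft. This obstacle consists of three
segments, and is neither convex nor smooth. Put
\[
m_n=c^{-1}\int\xi^n\,d\rho,\qquad
q_n=c^{-2}\iint(\xi+\xi')^n\,d\rho\,d\rho .
\]
By (\ref{inv}), $q_n$ is read off one angular Fourier coefficient of the
data. The recursion (\ref{rec}) becomes
\[
2m_n=q_n-\sum_{p=1}^{n-1}\binom np m_pm_{n-p}.
\]
For the star, $q_n=0$ unless $3$ divides $n$, while $q_3=1$ and
$q_6=23/4$. The recursion returns $m_3=1/2$ and $m_6=3/8$. These are the
first two moments of the arcsine law on $[0,1]$, which is the image of
$\rho/c$ under $\xi\mapsto\xi^3$. The full sequence sums to the Green's
function
\[
\tfrac13\log\big|2\xi^3-1+2\sqrt{\xi^6-\xi^3}\,\big| ,
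\]
whose zero set is the star.

{\em The hard disk.} For a disk of radius $a$, the eigenvalues of $H$ are
\[
\mu_\ell=2\pi(-1)^\ell\,\frac{I_\ell'(\kappa a)}{|K_\ell'(\kappa a)|},
\qquad\ell\ge0 .
\]
All of them except $\mu_0$ are double. As $\kappa\to0$ we have
$\mu_0\sim\pi a^2\kappa^2$ and $\mu_1\sim-\pi a^2\kappa^2$. So the monopole
and the dipoles have the same strength, and it is the sign that isolates
the monopole in Lemma \ref{L3}.

\section{Extensions and limitations}

\subsection{A receiver at a fixed angle from the source}

Let $Q$ be the rotation by an angle $\alpha$ in a fixed two dimensional
plane, and let $\beta_Q(k,\omega)=A(k,-Q\omega,\omega)$.

\begin{Proposition}
If $e^{ij\alpha}\ne-1$ for all $j\in\ZZ$, then Theorem \ref{T1} holds with
$\beta_Q$ in place of $\beta$.
\end{Proposition}

\begin{proof}
In (\ref{beta}) the second exponential becomes $e_{ikQ\omega}$. The proof
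of Proposition \ref{P1} then goes through with $Y(x+Q^{-1}y)$ in place of
$Y(x+y)$. The left side of (\ref{rec}) becomes
$c\int(Y+Y\circ Q^{-1})\,d\rho$. The eigenvalues of the map
$Y\mapsto Y+Y\circ Q^{-1}$ on $\mathcal H_n$ have the form
$1+e^{ij\alpha}$, so this map is invertible. The rest of \S\ref{S4} is
unchanged.
\end{proof}

\subsection{What is not covered}

In odd dimensions the Green's function is single valued in $k$. There is no
logarithmic variable, Lemma \ref{L2} has no counterpart, and we do not
settle the sound-hard problem there. For potentials, a single exterior
solution does not determine the scatterer, so the method does not solve the
problem of \cite{ER,RU}. We do not treat data at a single frequency.
Finally, the proofs use analytic continuation, and we make no claim about
stability.

\end{document}
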